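# On the generators of a principal ideal in a free associative algebra

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $K$ be a field of characteristic 0, $F_n=K\langle x_1,\dots,x_n\rangle$ the free associative algebra with unit, and $(f)$ the two-sided ideal generated by an element $f$. One calls $f$ *primitive* if some automorphism of $F_n$ takes it to $x_1$; in that case $F_n/(f)$ is free of rank $n-1$. G. Bergman asked whether the converse holds (see [SY]).

For free groups the corresponding statement is a theorem of Whitehead ([LS], Section II.5). For polynomials in two commuting variables it is the embedding theorem of Abhyankar and Moh ([AM]) and Suzuki ([Su]). Shpilrain and Yu showed in [SY] that the answer to Bergman's question is negative for every $n\ge3$. The case $n=2$, which is the noncommutative form of the Abhyankar–Moh–Suzuki theorem, has to my knowledge remained open. We show that here the answer is positive.

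The commutative theorem straightens the ideal $(f)$, but says nothing about its generator. So one needs to know how far a principal ideal of $F_n$ determines its generator. For free groups this was settled by Magnus ([Ma]): two elements with the same normal closure are conjugate, up to inversion.

In a free algebra two difficulties appear. First, generators of the same ideal need not be proportional. Each of the relations $x^2yx=1$ and $xyx^2=1$ says that $x$ is invertible and $y=x^{-3}$, so
$$(x^2yx-1)=(xyx^2-1).$$
Second, an ideal may contain nonzero elements of smaller degree than its generator:
$$yx-xy=xy(xyx-1)-(xyx-1)yx.$$

Nevertheless, we prove that *any two generators of a principal ideal of $F_n$ have the same degree* (Theorem 1). There is no hypothesis on $n$ or on the ideal. It follows that the generator is unique up to a scalar in many cases, among them the one needed for Bergman's question (Corollary 1).

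The closest earlier results are those of Makar-Limanov and Kolesnikov. In [ML] Makar-Limanov constructs a skew field in which every nonconstant polynomial equation has a root. This gives the Freiheitssatz, and in particular Theorem 1 for the unit ideal. Kolesnikov ([Ko]) proves that an equation with more than one homogeneous component has a nonzero root there. The case of Theorem 1 in which one generator is a variable can also be extracted from his theorem, although I have not seen this observed. For a general ideal we have to compare the roots of two equations, together with their multiplicities.

The proof of Theorem 1 is self-contained. We represent elements of $F_n$ by series whose coefficients are differential polynomials. If two such series have different degrees, then their Newton polygons disagree at infinity. We follow this disagreement through a chain of balls, down to a point where the two series vanish to different orders. This is impossible for generators of the same ideal. The argument uses characteristic 0 in several places, and we make no claim in positive characteristic.

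## 2 Acknowledgments

The idea of solving noncommutative equations term by term in a ring of formal symbols is due to Makar-Limanov ([ML]). Partial differential equations are put to a similar use in [MU]. The construction in the proof of Lemma 1 is Ritt's construction of the general solution of an irreducible differential polynomial ([Ri]).

## 3 The results

The *degree* of a nonzero element of $F_n$ is the greatest length of a word occurring in it.

**Theorem 1.** *Let $f$ and $g$ be nonzero elements of $F_n$ with $(f)=(g)$. Then $\deg f=\deg g$.*

Choose an order on the variables, and order words first by length and then lexicographically. The *leading word* of $g$ is the largest word occurring in it. A word is *unbordered* if no nonempty proper prefix of it is also a suffix.

**Corollary 1.** *Let $g\in F_n$ be nonconstant. Suppose that $g$ is homogeneous, or is primitive, or has an unbordered leading word. Then every generator of $(g)$ is a scalar multiple of $g$.*

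**Proof.** Let $f$ be a generator. By Theorem 1 it has the same degree $d$ as $g$.

If $g$ is homogeneous, then $(g)$ is a graded ideal, and its only elements of degree at most $d$ are the scalar multiples of $g$. The primitive case reduces to this one by an automorphism.

If the leading word $w$ of $g$ is unbordered, the reduction rule defined by $g$ has no ambiguities. By the diamond lemma ([Be], Theorem 1.2), the words not containing $w$ form a basis of $F_n/(g)$. Choose $c\in K$ so that $w$ does not occur in $f-cg$. This element of $(g)$ is a combination of words of length at most $d$ other than $w$. None of these contains $w$, so $f-cg=0$. ∎

For instance, the defining relations $xy-yx-1$ of the Weyl algebra and $xy-qyx$ of a quantum plane are determined by their ideals, up to a scalar. The primitive case answers Bergman's question.

**The Abhyankar–Moh–Suzuki theorem for the free algebra.** *Let $f\in K\langle x,y\rangle$. If the $K$-algebra $K\langle x,y\rangle/(f)$ is isomorphic to $K[t]$, then $f$ is primitive.*

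**Proof.** Let $\pi\colon K\langle x,y\rangle\to K[t]$ be a surjection with kernel $(f)$. We use the theorem of [AM] in the following form: in characteristic 0, if two nonconstant polynomials generate $K[t]$, then the degree of one divides the degree of the other.

Suppose that $\pi(x)$ and $\pi(y)$ are both nonconstant, say with $\deg\pi(y)=m\deg\pi(x)$. Replacing $y$ by $y-cx^m$, for a suitable $c\in K$, gives a new pair of free generators and lowers $\deg \pi(y)$. After finitely many such steps one of the two images is constant, and then the other has degree 1. An affine change now gives free generators $x',y'$ with $\pi(x')=t$ and $\pi(y')=0$.

The kernel of $\pi$ is therefore $(y')$. By Corollary 1, $f$ is a nonzero scalar multiple of $y'$. ∎

The polynomial ring in two variables can be treated in the same way.

**Corollary 2.** *If $K\langle x,y\rangle/(f)$ is isomorphic to $K[s,t]$, then $f$ is a scalar multiple of $xy-yx$.*

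Indeed, the quotient map factors through a surjection $K[x,y]\to K[s,t]$, which must be an isomorphism. Hence $(f)=(xy-yx)$, and Corollary 1 applies.

**Proof of Theorem 1.** By a *differential ring* we mean a commutative $K$-algebra with two commuting $K$-linear derivations $\partial_1,\partial_2$. Fix a differential field $k$ with the following properties.

(a) It contains elements $\xi_1,\dots,\xi_n$ whose derivatives $\partial_1^i\partial_2^j\xi_l$, for $i,j\ge0$, are algebraically independent over $K$.

(b) Every finite system of differential polynomial equations and inequations over $k$ that has a solution in a differential field extension has one in $k$.

Such a field is obtained from any field satisfying (a) by repeatedly adjoining solutions and taking unions.

Let $k\{U\}$ be the ring of differential polynomials in one unknown. It is the polynomial ring over $k$ in the variables $U_{ij}=\partial_1^i\partial_2^jU$. We give each $U_{ij}$ degree 1, so that the derivations preserve the grading.

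For $Q\ne0$ in $k\{U\}$ and $c\in k$, let the *multiplicity* $m_c(Q)$ be the lowest degree of a nonzero homogeneous component of $Q(c+U)$. It is additive on products, and it is positive exactly when $Q(c)=0$.

**Lemma 1.** *Let $Q,R\in k\{U\}$ be nonzero. If $m_c(Q)=m_c(R)$ for every $c\in k$, then $Q/R\in k$.*

**Proof.** The ring $k\{U\}$ is factorial, so after cancelling common factors we may assume that $Q$ and $R$ are coprime. Suppose that they do not both lie in $k$.

Order the $U_{ij}$ lexicographically by $(i+j,i)$. This order is preserved by both derivations, and each variable has finitely many predecessors. Let $V$ be the largest variable occurring in $QR$, and $q$ an irreducible factor of $QR$ involving $V$. By symmetry we may assume that $q$ divides $Q$, and hence not $R$. The polynomial $S=\partial q/\partial V$ is nonzero, and it is not divisible by $q$.

Let $B$ be the polynomial ring over $k$ in the variables $\le V$, and $\Omega$ the fraction field of $B/qB$. The natural map $e\colon B\to\Omega$ satisfies
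$$e(q)=0,\qquad e(S)\ne0,\qquad e(R)\ne0.$$
For each operator $\theta=\partial_1^i\partial_2^j\neq1$ we have
$$\theta q=S\cdot\theta V+(\text{a polynomial in variables smaller than }\theta V).$$
We extend $e$ to a ring homomorphism $k\{U\}\to\Omega$ by going through the remaining variables in increasing order. We choose $e(\theta V)$ so that $e(\theta q)=0$, and we send the variables not of this form to 0.

By Leibniz's rule, the map
$$T\longmapsto\sum_{i,j\ge0}e(\partial_1^i\partial_2^jT)\,\frac{s^it^j}{i!\,j!}$$
is a ring homomorphism $k\{U\}\to\Omega[[s,t]]$. Its kernel $\mathfrak p$ is a prime differential ideal which contains $q$ but not $R$. So the system $q=0$, $R\ne0$ has a solution in the fraction field of $k\{U\}/\mathfrak p$. By (b) it has a solution $c\in k$. Then $m_c(Q)>0=m_c(R)$, a contradiction. ∎

We now pass to series. For a differential domain $\Lambda$, write $\Lambda((h))$ for the ring of Hahn series $\sum_{\gamma\in\mathbf R}\lambda_\gamma h^\gamma$, with coefficients in $\Lambda$ and well-ordered support. The derivations act on the coefficients. We write $v$ for the least exponent of a series, with $v(0)=\infty$, and call the corresponding coefficient the *leading coefficient*.

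Put $\mathcal A=k((h))$. Let $\mathcal P\subset k\{U\}((h))$ be the ring of series whose coefficients have bounded degree. It is graded: $\mathcal P=\bigoplus_j\mathcal P_j$, where $\mathcal P_j$ consists of the series whose coefficients are homogeneous of degree $j$. The degree of an element of $\mathcal P$ always refers to this grading.

For $P=\sum P_\gamma h^\gamma$ and $w$ in $\mathcal P$, define
$$P(w)=\sum_\gamma P_\gamma(w)h^\gamma\in\mathcal P.$$
To see that this makes sense, recall that the sum of two well-ordered subsets of $\mathbf R$ is well-ordered, and that each of its elements arises as a sum in only finitely many ways. The supports of all the $P_\gamma(w)$ thus lie in a single well-ordered set, namely the set of sums of at most $\deg P$ elements of the support of $w$. So $P(w)$ has well-ordered support, and each of its coefficients is a finite sum.

By the same finiteness, substitution is associative and commutes with sums, products and derivations. In particular, for $a\in\mathcal A$ the translation $P\mapsto P(a+U)$ is invertible and preserves degrees. For $P\neq0$ we let $m_a(P)$ be the lowest degree of a nonzero homogeneous component of $P(a+U)$.

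Finally, we give $\mathcal P$ a second multiplication, the composition law for symbols:
$$P\star G=\sum_{j\ge0}\frac{h^j}{j!}\,\partial_2^jP\cdot\partial_1^jG.$$
It is associative, because both ways of bracketing $P\star G\star H$ give
$$\sum_{i,j,l\ge0}\frac{h^{i+j+l}}{i!\,j!\,l!}\;\partial_2^{i+j}P\cdot\partial_1^i\partial_2^lG\cdot\partial_1^{j+l}H.$$
So $(\mathcal P,\star)$ is a graded $K$-algebra with unit. Each coefficient of $P\star G$ is again a finite sum, so substitutions are also homomorphisms for $\star$.

The theorem rests on the next two statements.

**Lemma 2.** *The homomorphism of graded $K$-algebras $\Phi\colon F_n\to(\mathcal P,\star)$ with $\Phi(x_i)=\xi_iU$ is injective. In particular it preserves degrees.*

**Lemma 3.** *Let $P,G\in\mathcal P$ be nonzero. If $m_a(P)=m_a(G)$ for every $a\in\mathcal A$, then $\deg P=\deg G$.*

Granting these, suppose that $(f)=(g)$, and take $a\in\mathcal A$. Translation by $a$ is a homomorphism for $\star$, and each $\bigoplus_{j\ge m}\mathcal P_j$ is a two-sided ideal for $\star$. Hence $g\in(f)$ implies
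$$m_a(\Phi g)\ge m_a(\Phi f).$$
The opposite inequality follows from $f\in(g)$. Lemma 3 gives $\deg\Phi f=\deg\Phi g$, and Lemma 2 gives $\deg f=\deg g$.

**Proof of Lemma 2.** Suppose that $\Phi f=0$. Substituting $U=1$, we find that $f(\xi_1,\dots,\xi_n)=0$, where products are taken with $\star$. The left side is a power series in $h$ whose coefficients are differential polynomials over $K$ in the $\xi_i$.

By (a), we may replace the $\xi_i$ by arbitrary polynomials $p_i\in K[s,t]$, with $\partial_1=\partial/\partial s$ and $\partial_2=\partial/\partial t$. All the sums are then finite, and we may put $h=1$. The resulting product on $K[s,t]$ is the composition of differential operators, under the identification of $s^it^j$ with $s^i(d/ds)^j$. So $f$ is a polynomial identity of the Weyl algebra.

In characteristic 0, every linear endomorphism of the space of polynomials in $s$ of degree less than $N$ is the restriction of an operator in the Weyl algebra. So $f$ vanishes on $N\times N$ matrices over $K$, for every $N$. Apply this to the left multiplications by the $x_i$ on the quotient of $F_n$ by the words of length greater than $d$. For $d$ large we conclude that $f=0$. ∎

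**Proof of Lemma 3.** For $a\in\mathcal A$ and $r\in\mathbf R$, consider the ball
$$B(a,r)=\{b\in\mathcal A: v(b-a)\ge r\}.$$
Any point of a ball may serve as its center, and the ball shrinks strictly as $r$ increases. Let $P_{a,r}\in k\{U\}$ be the leading coefficient of $P(a+h^rU)$, and let $d_P(a,r)$ be its degree.

Write $P(a+U)=\sum_jP^{(j)}$ with $P^{(j)}\in\mathcal P_j$. Then
$$P(a+h^rU)=\sum_j h^{jr}P^{(j)}.$$
So $P_{a,r}$ is the sum of the leading coefficients of those $P^{(j)}$ for which $v(P^{(j)})+jr$ is least. These have different degrees, so they cannot cancel. Since only finitely many $j$ occur, we obtain the following properties.

1. We have $d_P(a,r)=\deg P$ for $r\ll0$, and $d_P(a,r)=m_a(P)$ for $r\gg0$.
2. For $r'$ slightly smaller than $r$, we have $d_P(a,r')=d_P(a,r)$.
3. For $r'$ slightly larger than $r$, we have $d_P(a,r')=m_0(P_{a,r})$.

Next let $b=a+h^rw$ be a point of $B(a,r)$, and let $c\in k$ be the coefficient of $h^0$ in $w$. The series $P(b+h^rU)$ is obtained from $P(a+h^rU)$ by substituting $w+U$ for $U$. Since $v(w)\ge0$, this gives
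$$P_{b,r}(U)=P_{a,r}(c+U).\tag{$*$}$$
In particular $d_P(a,r)$ depends only on the ball. All of this applies equally to $G$.

Call the ball $B(a,r)$ *bad* if $d_P(a,r)\ne d_G(a,r)$. We claim that every bad ball properly contains a bad ball. If $B(a,r)$ is bad, then $P_{a,r}$ and $G_{a,r}$ have different degrees. By Lemma 1 there is $c\in k$ with
$$m_c(P_{a,r})\ne m_c(G_{a,r}).$$
Put $b=a+ch^r$, and take $r'$ slightly larger than $r$. By $(*)$ and property 3, these two multiplicities are $d_P(b,r')$ and $d_G(b,r')$. So $B(b,r')$ is bad, which proves the claim.

Now suppose that $\deg P\ne\deg G$. By property 1 there are bad balls. Choose a maximal chain of bad balls, ordered by inclusion.

The balls of this chain have a common point $a$, defined as follows. If the chain contains some $B(b,r)$ with $r>\gamma$, let the coefficient of $h^\gamma$ in $a$ be that of $b$; this does not depend on the ball chosen. Otherwise let the coefficient be 0. A decreasing sequence in the support of $a$ lies in the support of a single such $b$, so the support of $a$ is well-ordered. Thus $a\in\mathcal A$, and the chain consists of the balls $B(a,r)$ with $r$ in a nonempty set $I\subset\mathbf R$.

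If $I$ is unbounded above, property 1 gives $m_a(P)\ne m_a(G)$, against the hypothesis. Otherwise put $\rho=\sup I$. The ball $B(a,\rho)$ is contained in every member of the chain, and it is bad by property 2. By the claim it properly contains another bad ball, which contradicts the maximality of the chain. So $\deg P=\deg G$, and Theorem 1 is established. ∎

**Note.** If $(f)=(g)$, then $(\phi f)=(\phi g)$ for every endomorphism $\phi$ of $F_n$. So $\phi f$ and $\phi g$ either both vanish or have the same degree. Taking $\phi(x_i)=x_i^{w_i}$, we see that Theorem 1 holds for every weighted degree with positive integer weights $w_1,\dots,w_n$.
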